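\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hq}{\widehat{q}}
\newcommand{\tz}{\widetilde{\zeta}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\title[Band edges and defects in three dimensions]{On the band edges of three-dimensional periodic media and the spectrum created by defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Helmholtz and Schr\"odinger operators in a three-dimensional periodic medium which is smooth and has a centre of inversion. We first prove that each end of each spectral gap is attained at only finitely many quasi-momenta. No genericity, simplicity or non-degeneracy is assumed. Results of this kind were previously available in dimensions one and two. We then turn to defects. Every localized defect creates at most finitely many eigenvalues in a gap, and the guided modes of every line defect in a gap are described by finitely many band functions. For the Helmholtz problem, the guided mode spectrum is purely absolutely continuous for all defect strengths outside a discrete set, and in particular for all weak defects.
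\end{abstract}

\maketitle

\section{Introduction}

A periodic medium, such as a photonic crystal or a semiconductor, transmits waves whose frequencies lie in its spectral bands and blocks those in its spectral gaps. Devices are made by disturbing the periodicity. A localized defect can trap a wave at a gap frequency, and a line defect can guide one. These defect modes emerge from the ends of the gap. Their number is therefore governed by the set of quasi-momenta at which the band functions attain those ends, which we call the edge set.

The usual scalar models are the Helmholtz operator $-\eps_0^{-1}\Delta$ and the Schr\"odinger operator $-\Delta+V_0$. We treat them together by studying
$$\eps_0^{-1}(-\Delta+V_0)$$
in $\R^3$, with periodic $\eps_0$ and $V_0$.

For line defects in the plane, Brown, Hoang, Plum and Wood \cite{BHPW1} showed that arbitrarily weak defects create guided modes. They also showed that, at a fixed quasi-momentum along the guide, these modes cannot accumulate at the ends of a gap, and they asked whether finitely many band functions describe all of them. Their proof of non-accumulation starts from the finiteness of the edge set. In their setting only one component of the quasi-momentum varies, so finiteness follows from analyticity. The existence of guided modes is studied further in \cite{BHPW2,KO}. Kuchment and Ong \cite{KO} raised the problem of showing that such modes are not bound states. This was done in the plane by Hoang and Radosz \cite{HR}, and for a homogeneous surrounding medium by Filonov and Klopp \cite{FKl}.

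With several quasi-momenta, analyticity no longer prevents a band function from being extremal along a curve. This does happen for spin-orbit Hamiltonians, where a weak defect then binds infinitely many states \cite{BGP}. The results on finiteness of the defect spectrum in three dimensions that we know of, such as \cite{Birman}, assume finitely many non-degenerate extrema. At the bottom of the spectrum this assumption is a theorem \cite{KS}. For the other edges it is a long-standing problem to decide how much of it holds (see \cite{Kuchment}). Klopp and Ralston \cite{KR} proved that edges are generically simple, and Tao and Yang \cite{TY} recently proved that they are generically isolated and non-degenerate. Such results give no information about a prescribed crystal. In two dimensions, Filonov and Kachkovskiy \cite{FK} proved that the edge set is always finite. To our knowledge, no corresponding result has been obtained in three dimensions beyond separable media.

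In this paper we ask whether the edge sets of a given three-dimensional crystal are finite. We show that they are, for every lattice and every gap, whenever the coefficients are smooth and have a centre of inversion (Theorem \ref{main}). We deduce that a localized defect creates only finitely many eigenvalues in a gap, and we answer the three-dimensional form of the question in \cite{BHPW1} for the gaps of these crystals (Theorem \ref{count}). We also exclude bound states in three-dimensional Helmholtz waveguides, apart from a discrete set of defect strengths (Theorem \ref{ac}). We do not settle the finiteness of the edge sets for crystals without a centre of inversion.

As in \cite{Thomas,FK}, we pass to quasi-momenta with large imaginary part. In two dimensions, a curve of extrema complexifies to a hypersurface, and one coordinate on it can be chosen at a convenient place. In three dimensions it has codimension two, and could in principle stay for ever among multiple resonances. We therefore select a point on it by maximizing a suitable function, in the spirit of Omori's maximum principle \cite{Omori}. At that point a Bloch function is concentrated either on at most two Fourier modes and their neighbours, or on one line of modes. The second case leads to a Hill equation, as in the directional compactifications of \cite{KT,BKT}. In neither case can the current of the Bloch function vanish, although it must vanish on a curve of extrema.

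Section \ref{formulation} fixes the operators and the notation. In section \ref{currents} we place the edge sets inside a complex analytic set, and in section \ref{finiteness} we prove that this set is discrete. Sections \ref{nonaccum} and \ref{guided} deal with defects.

\section{Formulation of the problem}\label{formulation}

Let $\Gamma\subset\R^3$ be a lattice and let $\Lambda=\{a: a\cdot\Gamma\subset2\pi\Z\}$ be its dual. Throughout, $\eps_0$ and $V_0$ are real, $\Gamma$-periodic $C^\infty$ functions with
\begin{equation}\label{even}
\eps_0>0,\qquad \eps_0(-x)=\eps_0(x),\qquad V_0(-x)=V_0(x).
\end{equation}
The operator $L_0=\eps_0^{-1}(-\Delta+V_0)$ with domain $H^2(\R^3)$ is self-adjoint in the $L^2$-space with weight $\eps_0$. It is unitarily equivalent to $H_0=\eps_0^{-1/2}(-\Delta+V_0)\eps_0^{-1/2}$ in $L^2(\R^3)$. The Floquet-Bloch transform
\begin{equation}\label{Floquet}
(Uf)(k)(x)=\sum_{\gamma\in\Gamma}e^{-ik\cdot(x+\gamma)}f(x+\gamma)
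\end{equation}
represents $H_0$ as the direct integral over $k\in\R^3/\Lambda$ of the operators
$$H_0(k)=\eps_0^{-1/2}\big((-i\nabla+k)^2+V_0\big)\eps_0^{-1/2}\quad\hbox{in } L^2(\R^3/\Gamma),$$
which have compact resolvent (see \cite{Kuchment}). We fix a bounded gap $(\mu_0,\mu_1)$ of $\sigma(L_0)$. The \emph{edge set} of $\mu\in\{\mu_0,\mu_1\}$ is
$$K_\mu=\{k\in\R^3:\ \mu\in\sigma(H_0(k))\}.$$

A medium with a defect is described by
$$L=\eps^{-1}(-\Delta+V),\qquad \eps=\eps_0+\eps_1,\quad V=V_0+V_1,$$
where $\eps_1,V_1$ are real, bounded and measurable, and $\inf\eps>0$. They need not be smooth or symmetric, and may change sign. We consider two kinds of defect.

For a \emph{localized defect}, $\eps_1$ and $V_1$ vanish outside a bounded set $D$.

For a \emph{line defect}, they are periodic along a non-zero vector of $\Gamma$, which after rotation and scaling is $(1,0,0)$. Their restrictions to $(0,1)\times\R^2$ vanish outside a bounded set $D\subset(0,1)\times\R^2$. In this case $L$ is the direct integral over $k_x\in[-\pi,\pi]$ of the operators $L(k_x)$ on $(0,1)\times\R^2$ with the quasi-periodic condition $u(x+(1,0,0))=e^{ik_x}u(x)$.

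For $z,w\in\C^3$ we write $z\cdot w=\sum z_jw_j$, \emph{without complex conjugation}, and $z^2=z\cdot z$. The Euclidean length is $|z|$.

\section{Bloch functions at band edges and their currents}\label{currents}

Fix $\mu\in\R$ and put $q=V_0-\mu\eps_0=\sum_{a\in\Lambda}\hq(a)e^{ia\cdot x}$. By \eqref{even}, $\hq$ is real and even. It decays faster than any power. For $k\in\C^3$ and $a\in\Lambda$ let
$$\zeta_a=k+a,\qquad Q_a=\zeta_a^2 .$$
On Fourier coefficients $\psi\in\ell^2(\Lambda)$, the operator $(-i\nabla+k)^2+q$ acts as
$$P(k)\psi=Q\psi+\hq*\psi .$$
Its matrix equals its transpose, and it is real for real $k$. We define the \emph{current} of $\psi$, and the set where it can vanish, by
$$J(\psi)=\sum_{a\in\Lambda}\psi_a^2\,\zeta_a\in\C^3,$$
$$Z=\{k\in\C^3:\ P(k)\psi=0\hbox{ and }J(\psi)=0\hbox{ for some }\psi\neq0\}.$$
The set $Z$ is invariant under translations by $\Lambda$.

\begin{lemma}\label{edge}
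If $\mu\in\{\mu_0,\mu_1\}$, then $K_\mu\subset Z$.
\end{lemma}

\begin{proof}
Let $k\in K_\mu$ and $y\in\R^3$. The eigenvalues of $H_0(k+ty)$ which equal $\mu$ at $t=0$ can be chosen analytic in $t$. Their derivatives at $0$ are the eigenvalues of the compression of $y\cdot\nabla_kH_0(k)$ to the eigenspace \cite[Chapters II and VII]{Kato}. None of them enters the gap, so all these derivatives vanish. Hence $\sum|\psi_a|^2\zeta_a=0$ for all $\psi\in\ker P(k)$. Since $P(k)$ is real, we may take $\psi$ real and non-zero.
\end{proof}

The Levi form of a real $C^2$ function $\Phi$ is $\cL\Phi(k;v)=\partial_z\partial_{\bar z}\Phi(k+zv)|_{z=0}$. Let $X$ be the set of non-isolated points of $Z$.

\begin{lemma}\label{max}
\begin{enumerate}
\item $Z$ and $X$ are closed analytic subsets of $\C^3$.
\item If $\Phi|_X$ has a local maximum at $k$, then $\cL\Phi(k;v)\leq0$ for some unit vector $v\in\C^3$.
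\item If $X\neq\emptyset$, then $|\Im k|$ is unbounded on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $k$ in a bounded open set $O$, choose a finite set $F\subset\Lambda$ such that $|Q_a|>2\norm{\hq}_1+1$ for $a\notin F$. A Neumann series solves the equations $(P(k)\psi)_a=0$, $a\notin F$, for $\psi$ in terms of $\psi|_F$, holomorphically in $k$. The remaining equations and $J(\psi)=0$ are homogeneous in $\psi|_F$. They define an analytic subset of $O\times\mathbb{P}(\C^F)$, whose projection is $Z\cap O$. By Remmert's theorem, the image of an analytic set under a proper holomorphic map is analytic \cite{Chirka}. So $Z$ is analytic, and $X$ is the union of its components of positive dimension.

(2) Otherwise $\cL\Phi$ is positive definite near $k$. There is a non-constant holomorphic map $\varphi$ from a disc into $X$ with $\varphi(0)=k$ \cite{Chirka}. Near $0$ the function $\Phi\circ\varphi$ is subharmonic and has a maximum at $0$, so it is constant. But its Laplacian is positive wherever $\varphi'\neq0$.

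(3) Otherwise, by periodicity, $|\Im k|^2$ attains its maximum on $X$. Its Levi form is $|v|^2/2$, which contradicts (2).
\end{proof}

We shall also need the following fact about Hill's equation.

\begin{lemma}\label{Hill}
Let $\omega>0$ and $s,E\in\C$, and let $(g_j)_{j\in\Z}$ be real, even and rapidly decreasing. Suppose that $(j^2f_j)\in\ell^2(\Z)$ and
$$\big((s+j\omega)^2-E\big)f_j+(g*f)_j=0,\qquad \sum_jf_j^2=0,\qquad \sum_jf_j^2(s+j\omega)=0 .$$
Then $f=0$.
\end{lemma}

\begin{proof}
Assume $f\neq0$. The function $u(t)=\sum f_je^{i(s+j\omega)t}$ solves $-u''+Gu=Eu$, where $G(t)=\sum g_je^{ij\omega t}$ is real and even. So does $\check u(t)=u(-t)$. The Wronskian $u'\check u-u\check u'$ is constant, and its mean is $2i\sum f_j^2(s+j\omega)=0$. Thus $\check u=\pm u$.

The Floquet multiplier of $u$ therefore equals its own reciprocal. So $E$ is a periodic or antiperiodic eigenvalue, and is real. An even or odd solution of a real equation is a constant multiple of a real function. Hence the mean of $u\check u=\pm u^2$ is not zero. But this mean equals $\sum f_j^2$.
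\end{proof}

\section{Finiteness of the edge sets}\label{finiteness}

In this section we assume $X\neq\emptyset$ and derive a contradiction. By Lemma \ref{max} there are points $k_0\in X$, with $\Re k_0$ in a fixed cell of $\Lambda$, for which $\rho=|\Im k_0|$ is as large as we wish. We set
$$N=\rho^{1/100},\qquad \tau=\rho^{-10},\qquad M=4\norm{\hq}_1+4 .$$
All statements below are for sufficiently large $\rho$. The constants $c,C>0$, and those implied by $O(\cdot)$, depend only on $q$ and $\Lambda$. We write $O(\rho^{-\infty})$ for a quantity which is $O(\rho^{-j})$ for every $j$. The norm $\norm{\cdot}$ is that of $\ell^2$.

Let $B=\{k:|k-k_0|\leq\rho/2\}$ and $\eta=\Im k$. For $k\in B$ we have $|k|\leq2\rho$, and
\begin{equation}\label{size}
|Q_a|\geq\tfrac12|a|^2\quad\hbox{if }|a|\geq10\rho,\qquad\quad \tfrac12\rho\leq|\zeta_a|\leq12\rho+|Q_a|\quad\hbox{for all }a.
\end{equation}

For $n\in\Lambda\setminus\{0\}$ choose $e_n=u_1+iu_2$, where $u_1,u_2,n/|n|$ is a real orthonormal basis, in such a way that $e_{-n}=\overline{e_n}$. The \emph{coordinates adapted to $n$} of $z\in\C^3$ are $z_-=z\cdot e_n$, $z_+=z\cdot\overline{e_n}$ and $z_0=z\cdot n/|n|$. In these coordinates
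\begin{equation}\label{coord}
z\cdot w=\tfrac12(z_+w_-+z_-w_+)+z_0w_0,\qquad |z|^2=\tfrac12(|z_+|^2+|z_-|^2)+|z_0|^2 .
\end{equation}
The cross products of vectors of $\Lambda$ lie in a lattice. So there is $c_0>0$ such that
\begin{equation}\label{sep}
|m\cdot e_n|=\frac{|m\times n|}{|n|}\geq\frac{c_0}{N}\qquad\hbox{if } 0<|n|\leq N\hbox{ and } m\in\Lambda\setminus\R n .
\end{equation}

\subsection{Choice of the quasi-momentum}

Each type of resonance occurs near a family of hypersurfaces in $\C^3$. We now find a point of $Z$ at which a single direction $v$ is almost tangent to all the relevant hypersurfaces passing nearby.

\begin{prop}\label{point}
There are $k\in Z\cap B$ and a unit vector $v\in\C^3$ with the following properties, in which $n\in\Lambda\setminus\{0\}$.
\begin{enumerate}
\item[(a)] If $\phi$ is supported in $F=\{a\in\Lambda:|a|\leq20\rho\}$ and $\norm{P(k)\phi}\leq\tau\norm{\phi}$, then $|J(\phi)\cdot v|\leq C\rho^{-9}\norm{\phi}^2$.
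\item[(b)] If $|n|\leq N$ and $|\eta\cdot n|\leq M$, then $|n\cdot v|\leq CN^2\rho^{-1/2}$.
\item[(c)] If $|n|\leq N^7$ and $|\eta\cdot n|\leq\rho^{3/5}$, then $|n\cdot v|\leq CN^{-6}$.
\item[(d)] If $|n|\leq N$ and $|\zeta_a\cdot e_n|\leq N^3/\rho$ for some $a\in\Lambda$, then $|e_n\cdot v|\leq CN^6/\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct one smooth function on $B$ for each property.

(1) Let $A=A(k)$ be the $F\times F$ block of $P(k)$, and set
$$\Phi_1=\rho^{-2}\log\det(A^*A+\tau^2).$$
As $F$ has $O(\rho^3)$ elements, $|\Phi_1|\leq C\rho\log\rho$. The derivative of $A$ in the direction $v$ is $A'=2\operatorname{diag}(\zeta_a\cdot v)$. Using $I-A(A^*A+\tau^2)^{-1}A^*=\tau^2(AA^*+\tau^2)^{-1}$, we find
$$\cL\Phi_1(k;v)=\rho^{-2}\tau^2\norm{(AA^*+\tau^2)^{-1/2}A'(A^*A+\tau^2)^{-1/2}}_{\rm HS}^2\geq0 ,$$
where HS denotes the Hilbert-Schmidt norm. Let $\phi$ be as in (a). Since $A^T=A$, we have $\norm{A^*\overline\phi}=\norm{A\phi}\leq\tau\norm{\phi}$. So both $(A^*A+\tau^2)^{1/2}\phi$ and $(AA^*+\tau^2)^{1/2}\overline\phi$ have norm at most $\sqrt2\,\tau\norm{\phi}$. As $\phi^TA'\phi=2J(\phi)\cdot v$, this gives
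\begin{equation}\label{L1}
|J(\phi)\cdot v|\leq\rho\tau\norm{\phi}^2\,\cL\Phi_1(k;v)^{1/2}.
\end{equation}

(2) For $R\geq1$ and $1\leq W\leq\rho$ let
$$S_{R,W}=\frac{\rho}{R^4}\sum_{0<|n|\leq R}\sqrt{(\eta\cdot n)^2+W^2}.$$
Then $|S_{R,W}|\leq C\rho^2$. The Levi form of $\sqrt{(\eta\cdot n)^2+W^2}$ is $\frac14W^2((\eta\cdot n)^2+W^2)^{-3/2}|n\cdot v|^2$, which is non-negative. Hence
\begin{equation}\label{L2}
|n\cdot v|^2\leq C\,\frac{R^4W}{\rho}\,\cL S_{R,W}(k;v)\qquad\hbox{if }0<|n|\leq R\hbox{ and } |\eta\cdot n|\leq W.
\end{equation}
We take $\Phi_2=S_{N,M}$ and $\Phi_3=S_{N^7,\rho^{3/5}}$. For $\Phi_3$ we have $R^4W/\rho=N^{-12}$.

(3) Fix a smooth function $\chi$ which equals $1$ on $[0,\frac14]$ and $0$ on $[\frac13,\infty)$. With $\sigma=N^3/\rho$, put
$$h(z)=\chi(N|z|/c_0)\log(|z|^2+\sigma^2),\qquad z\in\C.$$
Then $|h|\leq C\log\rho$ and $\partial\bar\partial h\geq-CN^2\log\rho$ everywhere, and $\partial\bar\partial h\geq1/(4\sigma^2)$ for $|z|\leq\sigma$. Let
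$$\Phi_4=N^{-6}\sum_{0<|n|\leq N}\ \sum_{w\in\Lambda\cdot e_n}h(k\cdot e_n+w).$$
By \eqref{sep}, the terms of each inner sum have disjoint supports. So $|\Phi_4|\leq1$, and for a unit vector $v$ the negative contributions to $\cL\Phi_4$ have total size at most $CN^{-1}\log\rho\leq1$. Thus $\cL\Phi_4\geq-1$, and under the hypothesis of (d)
\begin{equation}\label{L3}
|e_n\cdot v|^2\leq4\sigma^2N^6\big(\cL\Phi_4(k;v)+1\big).
\end{equation}

(4) The sum $\Phi_1+\dots+\Phi_4$ is $O(\rho^2)$ on $B$. So for a sufficiently large constant $C_1$, the function
$$\Phi=\Phi_1+\Phi_2+\Phi_3+\Phi_4-C_1|k-k_0|^2$$
is larger at $k_0$ than anywhere on $\partial B$. Its maximum over $X\cap B$ is therefore attained at an interior point $k$ of $B$. Lemma \ref{max} gives a unit vector $v$ with $\sum_j\cL\Phi_j(k;v)\leq C_1$, and so $\cL\Phi_j(k;v)\leq C_1+1$ for each $j$. Now (a)--(d) follow from \eqref{L1}--\eqref{L3}.
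\end{proof}

\subsection{Structure of the Bloch function}

We fix $k$ and $v$ as in Proposition \ref{point}, and $\psi$ with
$$P(k)\psi=0,\qquad\norm{\psi}=1,\qquad J(\psi)=0 .$$
Note that $\norm{Q\psi}\leq\norm{\hq}_1<M$. Hence the \emph{resonant set} $\cR=\{a\in\Lambda:|Q_a|\leq M\}$ is not empty. By \eqref{size} it lies in $\{|a|<10\rho\}$. Taking the imaginary part of $Q_b-Q_a$ gives
\begin{equation}\label{slab}
|\eta\cdot(b-a)|\leq M\qquad\hbox{for }a,b\in\cR.
\end{equation}

Let $d(r)$ be the norm of the restriction of $\psi$ to $\{p:\operatorname{dist}(p,\cR)\geq r\}$. Splitting $\hq$ at radius $\sqrt N$ in the equation $Q\psi=-\hq*\psi$, we obtain $d(r)\leq\frac14d(r-\sqrt N)+O(\rho^{-\infty})$ for $r>0$. By iteration,
\begin{equation}\label{decay}
d(N/10)=O(\rho^{-\infty}).
\end{equation}

We call $b\in\cR$ \emph{paired} if another point of $\cR$ lies at distance at most $N$ from it, and \emph{single} otherwise. For a single point $b$, let $\phi^b$ be the restriction of $\psi$ to $\{p:|p-b|\leq N/3\}$. A single point is \emph{active} if $\norm{\phi^b}\geq\rho^{-10}$. Let $\cE$ be the set of lattice points at distance at most $N/3$ from a paired or an active point. Since $\cR$ has $O(\rho^3)$ elements, \eqref{size} and \eqref{decay} give
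\begin{equation}\label{rest}
\sum_{p\notin\cE}|\psi_p|^2(1+|\zeta_p|)\leq C\rho^{-16}.
\end{equation}

\begin{lemma}\label{single}
Let $b$ be active. Then $J(\phi^b)=\beta_b\tz_b$ with $\beta_b\in\C$ and $\tz_b\in\C^3$ such that
$$|\beta_b|\geq\tfrac78\Vert\phi^b\Vert^2,\qquad|\tz_b-\zeta_b|\leq C,\qquad|\tz_b^{\,2}|\leq C,\qquad|\tz_b\cdot v|\leq C\rho^{-9}.$$
\end{lemma}

\begin{proof}
Write $\phi=\phi^b=\mathbf 1\psi$, where $\mathbf 1$ is the indicator function of the ball. Then $P(k)\phi=\hq*(\mathbf 1\psi)-\mathbf 1(\hq*\psi)$. The part of $\hq$ outside radius $N/10$ contributes $O(\rho^{-\infty})$. The other part involves only values of $\psi$ within $N/10$ of the boundary of the ball, and \eqref{decay} applies to these because $b$ is single. As $b$ is active, we obtain $\norm{P(k)\phi}\leq\tau\norm{\phi}$.

It follows that $\norm{Q\phi}\leq\frac M4\norm{\phi}$. All points $p\neq b$ of the ball have $|Q_p|>M$, so $\sum_{p\neq b}|\phi_p|^2\leq\frac1{16}\norm{\phi}^2$. Hence $\beta_b=\sum\phi_p^2$ satisfies the first inequality. With $w(p)=|p-b|$ we also have
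$$M\norm{w\phi}\leq\norm{wQ\phi}\leq\norm{\hq}_1\norm{w\phi}+\Big(\sum_n|n||\hq(n)|+N\tau\Big)\norm{\phi},$$
and so $\norm{w\phi}\leq C\norm{\phi}$.

Put $t_p=\phi_p^2/\beta_b$. Then $\sum t_p=1$ and $\sum|t_p|(1+|p-b|^2+|Q_p|)\leq C$. We define $\tz_b=\sum t_p\zeta_p=\zeta_b+\delta$, where $\delta=\sum t_p(p-b)=O(1)$. From $Q_p=Q_b+2\zeta_b\cdot(p-b)+|p-b|^2$ we get
$$\tz_b^{\,2}=\sum t_pQ_p-\sum t_p|p-b|^2+\delta^2=O(1).$$
The last inequality follows from Proposition \ref{point}(a).
\end{proof}

For distinct active points $a,b$ we have $2\tz_a\cdot\tz_b=\tz_a^{\,2}+\tz_b^{\,2}-(\tz_a-\tz_b)^2$ and $|a-b|>N$. Lemma \ref{single} therefore gives
\begin{equation}\label{Gram}
\tz_a\cdot\tz_a=O(1),\qquad\tz_a\cdot\tz_b=-\tfrac12|a-b|^2\big(1+O(N^{-1})\big).
\end{equation}

\begin{lemma}\label{two}
There are at most two active points.
\end{lemma}

\begin{proof}
Suppose that $b_1,b_2,b_3$ are active, and let $\ell$ be the largest of their distances. Two of the distances are at least $\ell/2$, and all exceed $N$. By \eqref{Gram}, the matrix $G=(\tz_{b_i}\cdot\tz_{b_j})$ satisfies
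$$|\det G|\geq2|G_{12}G_{13}G_{23}|-C\ell^4\geq(cN^2-C)\ell^4\geq1 .$$
But $\det G=\det(\tz_{b_1},\tz_{b_2},\tz_{b_3})^2$. Since $|\tz_{b_i}|\leq C\rho$ and $|\tz_{b_i}\cdot v|\leq C\rho^{-9}$, Cramer's rule gives $|v|\leq C\rho^{-7}$. This is impossible for a unit vector.
\end{proof}

\begin{lemma}\label{line}
Suppose that there is a paired point. Then there are $a,a+n\in\cR$ with $0<|n|\leq N$ such that, in the coordinates adapted to $n$,
\begin{equation}\label{pair}
\Big|(\zeta_a)_0+\frac{|n|}2\Big|\leq\frac M{|n|},\qquad|(\zeta_a)_-|\leq\frac{CN^2}{\rho},\qquad|(\zeta_a)_+|\geq c\rho .
\end{equation}
Moreover, all paired points and all active points lie on the line $a+\R n$.
\end{lemma}

\begin{proof}
Take any $a,a+n\in\cR$ with $0<|n|\leq N$. The first inequality follows from $Q_{a+n}-Q_a=2\zeta_a\cdot n+|n|^2$. Hence $(\zeta_a)_+(\zeta_a)_-=Q_a-(\zeta_a)_0^2=O(N^2)$. As $|\zeta_a|\geq\rho/2$, one of the two factors has modulus at least $c\rho$. Interchanging $a$ and $a+n$ replaces $n$ by $-n$ and interchanges the factors. So we may assume \eqref{pair}.

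By \eqref{slab}, \eqref{coord} and Proposition \ref{point}(b),(d),
\begin{equation}\label{null}
|v_0|\leq CN^2\rho^{-1/2},\qquad|v_-|\leq CN^6/\rho,\qquad1\leq|v_+|\leq2 .
\end{equation}
It follows that $\zeta_a\cdot v$ and $\zeta_{a+n}\cdot v$ are $O(N^6)$. The pair was arbitrary, so
\begin{equation}\label{tangent}
|\zeta_b\cdot v|\leq CN^6
\end{equation}
for every paired point $b$. By Lemma \ref{single}, this also holds for every active point.

Now fix one pair satisfying \eqref{pair}. Let $b\in\cR$ satisfy \eqref{tangent}, and write $\zeta=\zeta_b$. From \eqref{coord}, \eqref{null} and $|Q_b|\leq M$ we get
$$|\zeta_-|\leq CN^6+CN^2\rho^{-1/2}|\zeta_0|,\qquad|\zeta_0|^2\leq M+C\rho|\zeta_-| .$$
Therefore $|\zeta_-|\leq CN^6$ and $|\zeta_0|\leq CN^3\rho^{1/2}$. The real vector $m=b-a$ consequently satisfies $|m_+|=|m_-|\leq CN^6$ and $|m_0|\leq CN^3\rho^{1/2}$.

Choose $j\in\Z$ such that $n'=m-jn$ has $|n'_0|\leq|n|$. Then $|n'|\leq N^7$, and by \eqref{slab}
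$$|\eta\cdot n'|\leq M(1+|j|)\leq CN^3\rho^{1/2}\leq\rho^{3/5}.$$
If $m\notin\R n$, then Proposition \ref{point}(c) gives $|n'\cdot v|\leq CN^{-6}$. On the other hand, \eqref{sep} and \eqref{null} give
$$|n'\cdot v|\geq\tfrac12|n'_-||v_+|-|n'|(|v_-|+|v_0|)\geq\frac{c_0}{2N}-CN^{-41}.$$
These bounds are incompatible, so $m\in\R n$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{main}
Let $\eps_0,V_0$ be real, smooth and periodic with respect to any lattice in $\R^3$, and assume \eqref{even}. Then for every $\mu\in\R$ the set $Z$ is a closed discrete subset of $\C^3$. In particular, each end of each spectral gap of $L_0$ is attained at only finitely many quasi-momenta $k\in\R^3/\Lambda$.
\end{theorem}

\begin{proof}
By Lemmas \ref{edge} and \ref{max} it suffices to show that $X$ is empty. If it is not, we carry out the above construction along a sequence $\rho\to\infty$. After passing to a subsequence, the same one of the following two cases always occurs.

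(1) \emph{There is no paired point.} Then $\cE$ is the disjoint union of the balls about the active points. By \eqref{rest} and Lemma \ref{two} there are one or two of them. From $J(\psi)=0$, \eqref{rest} and Lemma \ref{single},
$$\sum_{b\ \rm active}\beta_b\tz_b=O(\rho^{-16}),\qquad\sum_{b\ \rm active}|\beta_b|\geq\frac12 .$$
For one active point this contradicts $|\tz_b|\geq c\rho$. For two, we take the product of the first relation with each $\tz_b$. By \eqref{Gram}, the matrix of the resulting $2\times2$ system has a bounded inverse. So $\beta_b=O(\rho^{-15})$ for both points, which is again a contradiction.

(2) \emph{There is a paired point.} Take $a,n$ from Lemma \ref{line} and let $\cA=\Lambda\cap(a+\R n)$. For $p\in\cA$ we have $(\zeta_p)_\pm=(\zeta_a)_\pm$ and
$$Q_p=s_p^2-E,\qquad\hbox{where } s_p=(\zeta_p)_0\hbox{ and } E=-(\zeta_a)_+(\zeta_a)_- .$$
If $p\in\cA\cap\cR$, then $|s_p^2-s_a^2|\leq2M$, so $|p-a|=|s_p-s_a|\leq CN$. By Lemma \ref{line}, $\cE$ is therefore contained in $\{p:|p-a|\leq CN\}$. For $p\in\cE\setminus\cA$, \eqref{sep} and \eqref{pair} give
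$$|Q_p|\geq|(\zeta_a)_+||(p-a)_-|-CN^2\geq c\rho/N .$$
Since $\norm{Q\psi}\leq C$, the restriction of $\psi$ to $\cE\setminus\cA$ has norm $O(N/\rho)$.

Let $f=\psi|_\cA$. Using \eqref{rest} we obtain $\norm{\psi-f}=O(N/\rho)$ and $J(f)=O(N^2/\rho)$. The coordinates $J(f)_+$ and $J(f)_0$ yield
\begin{equation}\label{limit}
\norm{f}\to1,\qquad\sum_{p\in\cA}f_p^2\to0,\qquad\sum_{p\in\cA}f_p^2s_p\to0 .
\end{equation}
Moreover $Qf+\hq*f\to0$ in $\ell^2(\cA)$. Passing to a further subsequence, either $|n|\to\infty$ or $n$ is fixed.

Suppose that $|n|\to\infty$. By \eqref{pair}, $s_p=t_p+O(1/|n|)$ with $t_p=(p-a)_0-|n|/2\in\R$, and
$$Q_p-Q_a=(t_p+|n|/2)\big(t_p-|n|/2+O(1/|n|)\big).$$
If $p\in\cA\setminus\{a,a+n\}$, both numbers $|t_p\pm|n|/2|$ are lengths of non-zero lattice vectors, and the larger equals $|t_p|+|n|/2$. Hence $|Q_p|\geq c(|s_p|+|n|)$, and the contribution of these points to \eqref{limit} tends to $0$. We are left with
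$$|f_a|^2+|f_{a+n}|^2\to1,\qquad f_a^2+f_{a+n}^2\to0,\qquad|n|(f_{a+n}^2-f_a^2)\to0,$$
which is impossible.

Suppose that $n$ is fixed. Write $\cA=a+\Z n_*$, where $n_*$ is a positive multiple of $n$, and index $f$ by $j\in\Z$. The numbers $s_a$ and $E$ are bounded, and so is $\norm{(j^2f_j)}$. Along a subsequence, $s_a$ and $E$ converge and $((1+|j|)f_j)$ converges in $\ell^2(\Z)$. By \eqref{limit}, the limit of $f$ has norm $1$ and satisfies the hypotheses of Lemma \ref{Hill} with $\omega=|n_*|$ and $g_j=\hq(jn_*)$. This is the final contradiction.
\end{proof}

\begin{remark}
\begin{enumerate}
\item The theorem also applies inside the bands. For each $\mu$, there are only finitely many $k\in\R^3/\Lambda$ at which $\mu$ is a simple eigenvalue of $H_0(k)$ with vanishing group velocity. Indeed, such points lie in $Z$ by the proof of Lemma \ref{edge}.
\item The acoustic operator $-\operatorname{div}b\nabla$, with $b$ smooth, positive, periodic and even, is covered. Take $\eps_0=1/b$ and $V_0=b^{-1/2}\Delta b^{1/2}$.
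\item Without \eqref{even}, the current is $\sum\psi'_a\psi_a\zeta_a$ with $\psi'\in\ker P(k)^T$. It could be small because $\psi$ and $\psi'$ are concentrated on different lattice points, and our argument does not exclude this.
\end{enumerate}
\end{remark}

\section{Non-accumulation of the defect eigenvalues}\label{nonaccum}

The extrema in Theorem \ref{main} may be degenerate. The next lemma shows that this does no harm.

\begin{lemma}\label{codim}
For every $\delta>0$ there is a closed subspace $Y\subset L^2(D)$ of finite codimension such that
$$\norm{|H_0(k)-\la|^{-1/2}(Uf)(k)}^2\leq\delta\norm{f}^2$$
for all $f\in Y$, $k\in\R^3$ and $\la\in(\mu_0,\mu_1)$.
\end{lemma}

\begin{proof}
The left side is $\Lambda$-periodic in $k$. By compactness it is enough to find $Y$ for $k$ in some neighborhood of a given point $k_*$. The map $f\mapsto(Uf)(k)$ is analytic in $k$, and for real $k$ its norm is bounded in terms of $D$.

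Choose $T>\mu_1$ outside $\sigma(H_0(k_*))$, so large that the spectrum above $T$ contributes at most $\frac\delta2\norm{f}^2$. Near $k_*$, the spectral projection $\pi(k)$ of $H_0(k)$ for $(-\infty,T)$ is analytic and of finite rank. The determinant of $(H_0(k)-\mu_0)(H_0(k)-\mu_1)$ on its range is real-analytic. By Theorem \ref{main}, it has no zero in a punctured neighborhood of $k_*$. By \L ojasiewicz's inequality \cite{BM}, its modulus is then at least $c|k-k_*|^m$ near $k_*$, for some integer $m\geq1$. Consequently
$$\operatorname{dist}\big(\sigma(H_0(k)),[\mu_0,\mu_1]\big)\geq c'|k-k_*|^m .$$

Let $Y$ consist of those $f$ for which all $k$-derivatives of $\pi(k)(Uf)(k)$ of order less than $m$ vanish at $k_*$. In an analytic basis of the range of $\pi(k)$, these are finitely many continuous linear conditions. For $f\in Y$ we have $\norm{\pi(k)(Uf)(k)}\leq C|k-k_*|^m\norm{f}$. So the spectrum below $T$ contributes at most $C|k-k_*|^m\norm{f}^2$, which is at most $\frac\delta2\norm{f}^2$ near $k_*$.
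\end{proof}

\begin{theorem}\label{count}
Under the assumptions of Theorem \ref{main}, the following hold.
\begin{enumerate}
\item For every localized defect, the spectrum of $L$ in $(\mu_0,\mu_1)$ consists of finitely many eigenvalues, each of finite multiplicity.
\item For every line defect, the same is true of $L(k_x)$, and the total multiplicity is bounded independently of $k_x$. There are finitely many continuous functions $\theta_j:[-\pi,\pi]\to[\mu_0,\mu_1]$ such that the eigenvalues of $L(k_x)$ in the gap, with multiplicity, are the numbers $\theta_j(k_x)$ different from $\mu_0$ and $\mu_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Adding $t\eps_0$ to $V_0$ and $t\eps$ to $V$ shifts all spectra by $t$. So we may assume $\inf V>0$ and $\mu_0>0$. Let $H$ denote $H_0$ in case (1), and its realization on $(0,1)\times\R^2$ with quasi-momentum $k_x$ in case (2). Put $w_1=V_1/\eps_0$ and $w_2=\eps_1/\eps_0$. The perturbed spectral problem is that of the pencil
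$$H+w_1-\la(1+w_2).$$

Choose $\delta>0$ with $\delta(\norm{w_1}_\infty+\mu_1\norm{w_2}_\infty)<1$. Let $\Pi$ be the orthogonal projection onto the space $Y$ of Lemma \ref{codim}, and let $r$ be the codimension of $Y$ in $L^2(D)$. For $f\in L^2(D)$, the number $\Vert|H-\la|^{-1/2}f\Vert^2$ is the mean of the left side in Lemma \ref{codim}. The mean is taken over all $k\in\R^3/\Lambda$ in case (1), and over those with first component $k_x$ modulo $2\pi$ in case (2). Thus $\norm{\Pi(H-\la)^{-1}\Pi}\leq\delta$ throughout the gap.

Set $w_i'=\Pi w_i\Pi$. By a Neumann series, $H+w_1'-\la(1+w_2')$ is invertible for all $\la\in(\mu_0,\mu_1)$. The operator $1+w_2'$ is positive definite, and each $w_i-w_i'$ has rank at most $2r$. A self-adjoint perturbation of rank at most $2r$ changes the dimension of the spectral subspace of an interval by at most $2r$. We use this twice. First we replace $w_1'$ by $w_1$ in
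$$(1+w_2')^{-1/2}(H+w_1')(1+w_2')^{-1/2}.$$
Then we replace $w_2'$ by $w_2$ in
$$(H+w_1)^{-1/2}(1+w_2')(H+w_1)^{-1/2},$$
whose spectral parameter is $1/\la$. The total multiplicity in the gap is thus at most $4r$, and $r$ does not depend on $k_x$.

It remains to define the $\theta_j$. Near a given value of $k_x$, choose $\la_*$ in the gap and in the resolvent set of $L(k_x)$. List the eigenvalues in $(\la_*,\mu_1)$ upwards, and continue the list with copies of $\mu_1$. List those in $(\mu_0,\la_*)$ downwards, and continue with copies of $\mu_0$. After conjugation by $e^{ik_xx_1}$, the resolvent at $\la_*$ is norm continuous in $k_x$. The min-max principle for this resolvent shows that the entries of the list are continuous. Two such local lists differ by a locally constant shift of the index. Finitely many of them therefore combine to one list on $[-\pi,\pi]$, and only finitely many of its entries ever enter the gap.
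\end{proof}

\section{Absolute continuity of the guided mode spectrum}\label{guided}

We finally consider a Helmholtz waveguide whose defect has variable strength:
$$L_\alpha=-(\eps_0+\alpha\eps_1)^{-1}\Delta .$$
Here $\eps_1$ is a line defect, and $\alpha\in\R$ is \emph{admissible}, meaning that $\inf(\eps_0+\alpha\eps_1)>0$. Note that $\mu_0>0$ in this case. On the cylinder $(\R/\Z)\times\R^2$ let
$$T(k_x,\la)=(-i\partial_1+k_x)^2-\partial_2^2-\partial_3^2-\la\eps_0 ,$$
with domain $H^2$. Where $T$ is invertible, $\eps_1T^{-1}$ is a Hilbert-Schmidt operator, because $\eps_1$ has compact support in the cylinder. The regularized determinant
$$\mathcal D(k_x,\la,\nu)={\det}_2\big(I-\nu\eps_1T(k_x,\la)^{-1}\big)$$
is then holomorphic, and it vanishes exactly when $T-\nu\eps_1$ has a non-trivial kernel.

By Theorem \ref{main}, there is a compact real interval $I_0$ of positive length which avoids, modulo $2\pi$, the first components of all points of $K_{\mu_0}\cup K_{\mu_1}$. Let $\Omega$ be the union of $\C\setminus\sigma(L_0)$ and two sufficiently small open discs about $\mu_0$ and $\mu_1$. Then $\Omega$ is connected and contains $[\mu_0,\mu_1]$, and $T$ is invertible on $I_0\times\Omega$.

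\begin{prop}\label{flat}
The analytic set
$$\cF=\{(\la,\nu)\in\Omega\times\C:\ \mathcal D(k_x,\la,\nu)=0\hbox{ for all }k_x\in I_0\}$$
is discrete.
\end{prop}

\begin{proof}
We first apply the argument of Thomas \cite{Thomas} at low frequencies. Let $\Omega_0$ be the set of non-real $\la$ with $|\la|\norm{\eps_0}_\infty<\pi^2$. For $k_x=\pi+it$ with $t\geq0$, the symbol of $T(k_x,0)$ is
$$(y+it)^2+|\xi|^2=\big(y+i(t+|\xi|)\big)\big(y+i(t-|\xi|)\big),\qquad y\in\pi+2\pi\Z,\ \xi\in\R^2 .$$
Its modulus is at least $\pi\max(\pi,t)$. So for $\la\in\Omega_0$ the operator $T(k_x,\la)$ is invertible on this half-line as well as on the real axis, and $\norm{T^{-1}}\to0$ as $t\to\infty$. Hence, for any $\nu$, the function $\mathcal D(\cdot,\la,\nu)$ is non-zero for large $t$, and it cannot vanish identically on $I_0$. Thus $\cF$ has no points with $\la\in\Omega_0$.

In particular $\cF$ has dimension at most one. Let $\cF_1$ be the union of its one-dimensional components, and put
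$$u(\la)=\sup\{-\log|\nu|:\ (\la,\nu)\in\cF_1\},\qquad\sup\emptyset=-\infty .$$
The set $\cF_1$ does not meet $\{\nu=0\}$, so it contains no line $\{\la\}\times\C$. Near any given $\la$, and for suitable arbitrarily large $R$, its points with $|\nu|<R$ are therefore the roots of a monic polynomial in $\nu$ with holomorphic coefficients. The largest modulus of the reciprocals of these roots has a subharmonic logarithm. It follows that $\max(u,-j)$ is subharmonic on $\Omega$ for every $j$, which is a classical observation of Hartogs. So $u$ is subharmonic or identically $-\infty$. Since $u=-\infty$ on the open set $\Omega_0$, the second alternative holds, and $\cF_1$ is empty.
\end{proof}

\begin{theorem}\label{ac}
Let $\eps_0$ be positive, smooth, periodic and even, and let $\eps_1$ be any line defect. There is a set $\mathcal S\subset\R\setminus\{0\}$, with only finitely many points in each bounded interval, such that for every admissible $\alpha\notin\mathcal S$ the spectrum of $L_\alpha$ in $(\mu_0,\mu_1)$ is purely absolutely continuous. In particular, this holds for all sufficiently small $|\alpha|$.
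\end{theorem}

\begin{proof}
Let $\mathcal S$ consist of the real numbers $\nu/\la$ with $(\la,\nu)\in\cF$ and $\la\in[\mu_0,\mu_1]$. By Proposition \ref{flat} it is locally finite, and it does not contain $0$.

Let $\alpha\notin\mathcal S$ be admissible. The eigenvalues of $L_\alpha(k_x)$ in the gap are isolated and of finite multiplicity. They are therefore covered by countably many branches, each analytic on an interval of $k_x$ \cite{Kato}. Suppose that one branch is a constant $\la$. Then the real-analytic function $\mathcal D(\cdot,\la,\alpha\la)$ vanishes on an interval, and hence on $\R$. This gives $\alpha\in\mathcal S$, contrary to our choice.

So no branch is constant, and under each branch the preimage of a null set is a null set. By the direct integral decomposition, the spectral projection of $L_\alpha$ vanishes on every null subset of the gap.
\end{proof}

\begin{remark}
\begin{enumerate}
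\item If $\eps_0$ is merely periodic, bounded and bounded away from zero, the same proofs apply with $\Omega=\C\setminus\sigma(L_0)$ and any $I_0$. Thus, without smoothness or symmetry, the spectrum of $L_\alpha$ in all gaps is purely absolutely continuous for all but countably many admissible $\alpha$. Theorem \ref{main} is what prevents the exceptional values from accumulating.
\item We do not know whether exceptional values of $\alpha$ actually occur. In the planar problem they do not \cite{HR}.
\end{enumerate}
\end{remark}

\end{document}
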